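\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\w}{\omega}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mS}{\mathcal{S}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title[Knotted holomorphic tori]{Knotted holomorphic tori and the deformation type of symplectic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simply connected symplectic $4$-manifold is not determined, even up to deformation, by its homeomorphism type, its symplectic and Chern classes, and its Seiberg--Witten invariants. There are infinitely many examples in the homeomorphism type of every elliptic surface $E(n)$, including $\CP^2\#9\overline{\CP^2}$ and the K3 surface. We distinguish them by counting holomorphic tori according to how they are knotted. For the knot surgery manifolds $E(n)_K$, we prove that the symplectic deformation type determines a hyperbolic fibred knot $K$ up to finitely many possibilities, and that it determines $K$ exactly within a family of cables.
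\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Call two closed symplectic $4$-manifolds $(Y,\w)$ and $(Y',\w')$ \emph{equivalent} if there is a diffeomorphism $f:Y\to Y'$ such that $f^*\w'$ is joined to $\w$ by a path of symplectic forms. No condition is placed on cohomology classes along the path, so this is weaker than being symplectomorphic.

On a rational or ruled surface, a symplectic form is determined up to diffeomorphism by its cohomology class \cite{LM96,LL01}. This underlies the work of Anjos, Li, Li and Pinsonnault \cite{ALLP}, who describe the stability of symplectomorphism groups of rational surfaces with $\chi\le12$ in terms of homology classes of embedded spheres. They point out that the same uniqueness might hold on every $4$-manifold. Behind this lies a more basic question. Does a simply connected symplectic $4$-manifold carry any information beyond its intersection form, the classes $[\w]$ and $c_1$, and its Seiberg--Witten invariants? By Taubes's theorem \cite{TaBook}, counting embedded curves by homology class gives nothing more.

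To our knowledge this question was open. The inequivalent forms of McMullen--Taubes \cite{MT99} and Smith \cite{Sm00} are distinguished by their Chern classes. The examples of Fintushel--Stern \cite{FS99a} with equal Seiberg--Witten invariants are distinguished by passing to covers. The cohomologous non-isotopic forms found recently on irrational ruled surfaces and on $T^4$ (see \cite{T4} and the references there) are diffeomorphic to each other. The invariants of Auroux--Katzarkov \cite{AK00} are complete, but are very hard to compare. For the traditional test case of the Horikawa surfaces, see \cite{AAK}.

In this paper we answer the question in the affirmative. Our examples are built from tori of the following kind.

\begin{dfn}\label{good}
A torus $T$ in a closed symplectic $4$-manifold $(X,\w)$ is \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item it is a regular fibre of a holomorphic elliptic fibration $\pi:U\to B$ over a disc or a sphere, where $U\subset X$ is an open set with an $\w$-tame complex structure, all fibres are reduced and irreducible, and one fibre is a cusp;
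\item $X\setminus T$ is simply connected and contains no exceptional sphere.
\end{enumerate}
\end{dfn}

The fibre of the elliptic surface $E(n)$, $n\ge1$, is good, with $U=X$.

\begin{thm}\label{main}
Let $X$ be $E(n)$ with $n\ge1$, or any closed symplectic $4$-manifold with $b^+>1$ that contains a good torus. There are minimal symplectic manifolds $(Y_i,\w_i)$, $i\ge1$, all homeomorphic to $X$, such that for $i\ne j$
\begin{enumerate}[label=(\roman*)]
\item some homeomorphism $Y_i\to Y_j$ matches the classes of the symplectic forms, the first Chern classes and the Seiberg--Witten invariants;
\item $(Y_i,\w_i)$ is equivalent neither to $(Y_j,\w_j)$ nor to $(Y_j,-\w_j)$.
\end{enumerate}
\end{thm}

The case $n=1$ is the homeomorphism type of the rational surface with $\chi=12$. The $Y_i$ are knot surgery manifolds $X_K$ in the sense of Fintushel and Stern \cite{FS98}. These are symplectic when $K$ is fibred, and their Seiberg--Witten invariants depend only on the Alexander polynomial of $K$. Fintushel and Stern asked to what extent $X_K$ determines $K$. The next two theorems address the symplectic form of this problem.

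\begin{thm}\label{stretch}
Let $n\ge1$ and let $K,K'$ be hyperbolic fibred knots. If $E(n)_K$ and $E(n)_{K'}$ are equivalent, then the monodromies of $K$ and $K'$ have the same stretch factor. Consequently, each equivalence class contains $E(n)_K$ for only finitely many hyperbolic fibred knots $K$.
\end{thm}

Write $K^\sharp$ for the $(2,1)$-cable of the $(2,1)$-cable of $K$.

\begin{thm}\label{cable}
Let $n\ge1$ and let $K,K'$ be non-trivial fibred knots. If $(E(n)_{K^\sharp},\w)$ is equivalent to $(E(n)_{K'^\sharp},\w')$, then $K$ and $K'$ are isotopic as oriented knots. If it is equivalent to $(E(n)_{K'^\sharp},-\w')$, then $K$ is isotopic to the reverse of $K'$.
\end{thm}

The knot $8_{17}$ is fibred and is not isotopic to its reverse \cite{Kaw79}. This gives the following corollary; examples with infinite fundamental group are due to Kharlamov and Kulikov \cite{KK02}.

\begin{cor}
For each $n\ge1$ there is a symplectic manifold $(Y,\w)$ homeomorphic to $E(n)$ that is not equivalent to $(Y,-\w)$.
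\end{cor}

We do not know whether the manifolds $Y_i$ are diffeomorphic, so we do not settle the uniqueness question raised in \cite{ALLP}. We do obtain an alternative.

\begin{cor}\label{alternative}
At least one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item Some smooth manifold homeomorphic to $\CP^2\#9\overline{\CP^2}$ carries infinitely many cohomologous symplectic forms, no two of which are diffeomorphic.
\item There are infinitely many pairwise non-diffeomorphic symplectic manifolds homeomorphic to $\CP^2\#9\overline{\CP^2}$ with the same Seiberg--Witten invariants.
\end{enumerate}
\end{cor}

The proofs rest on one observation. The cobordism that makes Taubes's count of tori invariant \cite{Ta96} consists of \emph{embedded} tori, so only isotopic tori can cancel. Homologous symplectic tori are often not isotopic \cite{FS99b,Vi04}, and the count can therefore be refined. In $X_K$, the holomorphic tori come from periodic orbits of the monodromy, as in Ionel--Parker \cite{IP99}. Although $X_K$ is simply connected, the complements of these tori remember how the orbits are knotted and linked in $S^3$. This is a four-dimensional relative of the persistence of periodic orbits under isotopy \cite{AF83}.

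\subsection*{Organization of the paper}
Section~\ref{s:inv} defines the refined count in a primitive class, and Section~\ref{s:surgery} computes it for $X_K$. Theorems~\ref{main} and~\ref{cable} and Corollary~\ref{alternative} are proven in Section~\ref{s:cables}. Theorem~\ref{stretch} needs tori in divisible classes and is proven in Section~\ref{s:stretch}.

\subsection*{Convention}
We identify $H_2$ with $H^2$. Knots are oriented, and $E(K)$ is the exterior of $K$. A \emph{$J$-curve} is the image of a simple $J$-holomorphic map from a closed connected surface, and a \emph{$J$-cycle} is a positive integral combination of $J$-curves. For transversality, compactness, positivity of intersections and the adjunction formula we refer to \cite{We18}.

\section{Counting tori by the groups of their complements}\label{s:inv}

In this section $(Y,\w)$ is minimal and is neither rational nor ruled, and $A\ne0$ is a class with $A\cdot A=c_1\cdot A=0$.

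\subsection{Limits of embedded tori}

In such a manifold every connected embedded symplectic surface has $c_1\le0$ \cite[Corollary 1.5]{MS96}. The same holds for every $J$-curve with $J$ tame, since it can be perturbed and smoothed to such a surface \cite{McD91}. Hence every component $C$ of a $J$-cycle in class $A$ has $c_1\cdot C=0$.

We call a tame $J$ \emph{admissible} if no $J$-cycle in class $A$ has a component of genus zero. Simple spheres with $c_1=0$ have index $-2$. So generic structures are admissible, and so are all members of a generic path with admissible endpoints.

\begin{lma}\label{limit}
Let $J_k\to J$ with $J$ admissible, and let $C_k$ be embedded $J_k$-holomorphic tori in class $A$. A subsequence converges smoothly to an unbranched cover of an embedded $J$-holomorphic torus $C$. If the cover has degree at least $2$, then the pull-back of the normal Cauchy--Riemann operator of $C$ has a non-zero kernel element whose average over the deck group is zero.
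\end{lma}

\begin{proof}
A subsequence converges to a stable map, whose image is a connected cycle $\sum m_iB_i$. Each $B_i$ has positive genus and $c_1\cdot B_i=0$. By adjunction $B_i\cdot B_i\ge0$, with equality only for an embedded torus. Since $A\cdot A=0$, all the numbers $B_i\cdot B_j$ vanish. So the cycle is a multiple of one embedded torus $C$.

The domain of the stable map has arithmetic genus one, and its non-constant components cover $C$. By stability it is a smooth torus, and the cover is unbranched by Riemann--Hurwitz. The convergence is therefore smooth, and $C_k$ is the graph of a section $\xi_k\to0$ of the pulled-back normal bundle.

Let $g\ne1$ be a deck transformation. Then $\xi_k-g^*\xi_k$ is non-zero, because $C_k$ is embedded, and it has average zero. As a difference of two solutions of the same equation, it solves a linear equation, which converges to the pulled-back normal equation. Normalizing and passing to the limit gives the kernel element.
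\end{proof}

\subsection{The invariant}

A \emph{marked group} $\bG=(G,\mu)$ is a group with a conjugacy class. An oriented connected embedded surface $C\subset Y$ has the marked group
\[
\bG(C)=\bigl(\pi_1(Y\setminus C),\ \text{positive meridian of }C\bigr),
\]
whose isomorphism type is unchanged by isotopy. Let $\mM(J,\bG)$ be the space of embedded $J$-holomorphic tori $C$ in class $A$ with $\bG(C)\cong\bG$.

\begin{prp}\label{invariant}
Let $A$ be primitive. If $J$ is admissible and all tori in $\mM(J,\bG)$ are regular, then $\mM(J,\bG)$ is finite. Its cardinality modulo $2$, denoted $\Gr(Y,\w;A,\bG)$, depends only on $A$, $\bG$ and the deformation class of $\w$. For fixed $A$ it vanishes for all but finitely many isomorphism types $\bG$.
\end{prp}

\begin{proof}
Since $A$ is primitive, the cover in Lemma~\ref{limit} has degree one. So the space of tori in class $A$ over a compact family of admissible structures is compact, and $\bG(C)$ is locally constant on it. Regular tori are isolated, as their index is zero. This proves the first statement, and taking $J$ generic proves the last.

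Join two choices $(\w_0,J_0)$ and $(\w_1,J_1)$ by a generic path. By adjunction, every genus one $J_\tau$-curve in class $A$ is embedded. Hence $\bigcup_\tau\mM(J_\tau,\bG)$ is an open and closed part of the parametrized moduli space. It is a compact $1$-manifold with boundary $\mM(J_0,\bG)\sqcup\mM(J_1,\bG)$.
\end{proof}

Replacing $J$ by $-J$ reverses the tori and their meridians, so
\begin{equation}\label{conjugate}
\Gr\bigl(Y,-\w;-A,(G,\mu^{-1})\bigr)=\Gr\bigl(Y,\w;A,(G,\mu)\bigr).
\end{equation}

\section{Holomorphic tori in knot surgery manifolds}\label{s:surgery}

\subsection{The symplectic manifold $X_K$}

Let $T\subset X$ be a good torus. Trivialize $\pi$ near $T$ so that $\w$ restricts to $a\,d\theta\wedge dt$ on each fibre $T^2=(\RR/\ZZ)^2$. After a deformation, $\w$ is a product form near $\nu(T)=T^2\times D_0$, where $D_0$ is a closed disc. To see this, cut off a primitive of the difference between $\w$ and a product form by a function on the base, and add a large non-negative form pulled back from the base. The fibres remain symplectic throughout.

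Let $K$ be a fibred knot with fibre $\Sigma$ of genus $g\ge1$. Give $\Sigma$ an area form $\sigma$ with the same total area as $D_0$. Represent the monodromy by an area-preserving map $\phi$ that is the identity on a closed collar $\Sigma_\partial$ of the boundary. Then $E(K)$ is the mapping torus of $\phi$, with fibration coordinate $t$. The flow lines of $\partial_t$ through $\Sigma_\partial$ are meridians $m$, and $\partial\Sigma$ is the longitude $\ell$. Put
\[
Q=S^1_\theta\times E(K),\qquad X_K=\bigl(X\setminus\operatorname{int}\nu(T)\bigr)\cup Q,
\]
matching $(\theta,t)$ and identifying $\partial\Sigma$ with $\partial D_0$. The form $a\,d\theta\wedge dt+\sigma$ on $Q$ extends $\w$ to a symplectic form $\w_K$. By Moser's argument, its equivalence class does not depend on the choice of $\sigma$ and $\phi$.

\begin{lma}\label{vk}
Let $\delta\subset B$ be an arc from $D_0$ to the critical value of the cusp, avoiding the other critical values. If a surface $C\subset X\setminus\nu(T)$ is disjoint from $\pi^{-1}(\delta)$, then $\pi_1(X_K\setminus C)\cong\pi_1(X\setminus C)$, compatibly with meridians.
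\end{lma}

\begin{proof}
The $\theta$-circle and $m$ are null-homotopic in $\pi^{-1}(\delta)$, and they normally generate both $\pi_1(Q)$ and $\pi_1(\nu(T))$. So both groups are the quotient of $\pi_1(X\setminus(\nu(T)\cup C))$ by the normal closure of $\ell$.
\end{proof}

In particular $X_K$ is simply connected. We recall its other standard properties \cite{FS98}. Collapsing $E(K)$ to a solid torus gives an isometry $H_2(X_K)\cong H_2(X)$, which is realized by a homeomorphism by Freedman's theorem. The class $T$ is primitive, and under this isometry
\begin{equation}\label{classes}
[\w_K]=[\w],\qquad c_1(X_K)=c_1(X)-2gT.
\end{equation}
If $b^+>1$, then
\begin{equation}\label{sw}
SW_{X_K}=SW_X\cdot\Delta_K(e^{2T}).
\end{equation}
For $X=E(1)$, the Seiberg--Witten invariants in each chamber are likewise determined by $\Delta_K$ \cite[Section 5]{FS98}.

The manifold $X_K$ is the symplectic sum of $X$ and the aspherical manifold $S^1\times S^3_0(K)$ along tori. Neither summand is a sphere bundle with the torus as a section, and neither has an exceptional sphere disjoint from the torus. So $X_K$ is minimal by Usher's theorem \cite{Us06}. It is not $\CP^2$ or $S^2\times S^2$, since $T\ne0$ and $T\cdot T=c_1\cdot T=0$. Thus Section~\ref{s:inv} applies to $X_K$ and the multiples of $T$.

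\subsection{An adapted almost complex structure}

If $B$ is a sphere, put $B_1=B$. Otherwise let $B_1\subset B$ be a closed disc containing $D_0$ and $\delta$ in its interior, with no critical value on its boundary. Let $D_1,\dots,D_r$ be small open discs around the critical values in $B_1$, and let $O=X\setminus\pi^{-1}(B_1)$. For $X=E(n)$ the set $O$ is empty.

A \emph{leaf} is a fibre of $\pi$ over $B_1\setminus(D_0\cup\dots\cup D_r)$ or a torus $T^2\times\{x\}$ with $x\in\Sigma_\partial$. The leaves form a compact connected family. A periodic orbit of $\phi$ outside $\Sigma_\partial$, of period $q$, suspends to a knot $\gamma\subset E(K)$. It gives a torus $T_\gamma=S^1\times\gamma$ in class $qT$.

\begin{prp}\label{adapted}
There is an $\w_K$-tame structure $J_0$ for which the leaves and the tori $T_\gamma$ are holomorphic, and every other component of a $J_0$-cycle in a class $qT$ lies in $O$. The restriction $J_0|_O$ is independent of $K$, and all $J_0$-curves in $O$ are regular. In particular $J_0$ is admissible for all these classes.
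\end{prp}

\begin{proof}
On $Q$, let $J_0\partial_\theta=\partial_t$, and let $J_0$ preserve the tangent planes of the pages $\Sigma$ and be $\sigma$-compatible there. Take it to be a product near the boundary. Extend it to a tame structure making the fibres over $B_1$ holomorphic and equal to the given complex structure near each $U_j=\pi^{-1}(D_j)$, $j\ge1$.

We modify it on $U_j$, following an idea of Lee and Parker \cite{LP07}. Choose a nowhere zero holomorphic $2$-form $\Omega$ and a positive $(1,1)$-form $\eta$ near $\overline{U_j}$, and a smooth function $\chi\ge0$ on $B$ that is positive exactly on $D_j$. For small $\epsilon>0$, the forms $\operatorname{Im}\Omega$ and $\operatorname{Re}\Omega-\epsilon\chi\eta$ span the anti-invariant forms of a nearby tame almost complex structure. We take this as $J_0$. Anti-invariant forms vanish on complex lines, so $\operatorname{Re}\Omega$ is positive on the $J_0$-complex lines in $U_j$. But $\operatorname{Re}\Omega$ is exact there, since $H_2(U_j)$ is generated by a fibre. Hence $U_j$ contains no $J_0$-curve. Finally, make $J_0$ generic on $O$, independently of $K$.

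Let $C$ be a component of a cycle in class $qT$. Every component meets the leaves non-negatively, so $C\cdot T=0$. Thus $C$ is a leaf or is disjoint from all leaves. In the second case it lies in $O$ or in $Q$. If $C\subset Q$, then $\int_C\sigma=0$, because $H_2(Q)$ is generated by $T$. The form $\sigma$ is positive on every complex line except the one spanned by $\partial_\theta$ and $\partial_t$. So $C$ is some $T_\gamma$. Spheres with $c_1=0$ do not occur in $O$, by regularity.
\end{proof}

\begin{lma}\label{normal}
\begin{enumerate}[label=(\roman*)]
\item On a finite connected cover of a leaf, every kernel element of the normal operator is pulled back from the leaf.
\item Let $\gamma$ have period $q$. On a connected $d$-fold cover of $T_\gamma$, the normal operator is injective if $d\phi^{ql}$ has no fixed vector along $\gamma$ for any $l$ dividing $d$.
\item If $\gamma$ is non-degenerate, then $T_\gamma$ is regular, and its sign is the fixed point index $\ind(\gamma)$.
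\end{enumerate}
\end{lma}

Here the sign of a regular torus is given by the mod $2$ spectral flow from its normal operator to an invertible complex linear one.

\begin{proof}
(i) The normal bundle has degree zero, so non-zero kernel elements vanish nowhere. The kernel therefore has real dimension at most two, and the nearby leaves already supply two dimensions.

(ii), (iii) The normal operator is $\partial_\theta+L$, where $L=J_0\partial_t$ acts on vector fields along $\gamma$. The operator $L$ is symmetric because $\phi$ preserves $\sigma$. Expanding in eigenvectors of $L$ shows that a solution which is periodic in $\theta$ is independent of $\theta$ and lies in $\ker L$. It is thus a fixed vector of an iterate of $d\phi$. This gives (ii), and also regularity, since the index is zero. The same argument applies along any path of symmetric operators $L$. So the mod $2$ spectral flow is that of $L$, which is the sign of $\det(1-d\phi^q)$; compare \cite{IP99}.
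\end{proof}

\subsection{The fixed point formula}

For a fixed point $x\notin\Sigma_\partial$ with orbit $\gamma_x$, put
\[
\bG_x=\bigl(\pi_1(S^3\setminus\gamma_x)/\langle\!\langle K\rangle\!\rangle,\ \text{meridian of }\gamma_x\bigr).
\]

\begin{thm}\label{formula}
Suppose that $\phi$ has finitely many fixed points outside $\Sigma_\partial$, all non-degenerate. For every non-trivial marked group $\bG$,
\[
\Gr(X_K,\w_K;T,\bG)\equiv c(\bG)+\#\{x:\bG_x\cong\bG\}\pmod 2.
\]
The function $c$ is independent of $K$, has finite support, and vanishes for $X=E(n)$.
\end{thm}

\begin{proof}
We use $J_0$. The leaves are all isotopic, and their complements are simply connected by Lemma~\ref{vk}. So $\mM(J_0,\bG)$ consists of tori in $O$ and tori $T_{\gamma_x}$, all of which are regular.

The tori in $O$ with non-trivial group form a compact, hence finite, set. By Proposition~\ref{adapted} and Lemma~\ref{vk}, this set and its marked groups do not depend on $K$. They contribute $c$.

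Since $X\setminus\nu(T)$ is simply connected, $\pi_1(X_K\setminus T_{\gamma_x})$ is the quotient of $\pi_1(S^1\times(E(K)\setminus\gamma_x))$ by the $\theta$-circle, $m$ and $\ell$. Killing the first two gives $\pi_1(S^3\setminus\gamma_x)$, in which $\ell$ represents $K$. Hence $\bG(T_{\gamma_x})=\bG_x$.
\end{proof}

\section{Cable knots}\label{s:cables}

Let $K$ be a non-trivial fibred knot and $K_1$ its $(2,1)$-cable, so that $K^\sharp$ is the $(2,1)$-cable of $K_1$. Both cables are fibred, and $\Delta_{K^\sharp}(t)=\Delta_K(t^4)$. Let $m_1,\ell_1$ be the meridian and longitude of $K_1$. Let $M_K$ be the Dehn filling of $E(K_1)$ along $m_1+2\ell_1$, and put
\[
\bG_K=(\pi_1(M_K),m_1).
\]

\subsection{The marked group of a cable}

\begin{lma}\label{onefixed}
The monodromy of $K^\sharp$ has a representative with exactly one fixed point $x$ outside $\Sigma_\partial$. This point is non-degenerate, and $\bG_x\cong\bG_K$.
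\end{lma}

\begin{proof}
A tubular neighbourhood $V$ of $K_1$ is Seifert fibred by curves of slope $m_1+2\ell_1$. The core $K_1$ is the only exceptional fibre, and $K^\sharp$ is a regular fibre. A page of $K^\sharp$ meets $E(K_1)$ in two pages of $K_1$, which the monodromy exchanges. It meets $V$ in a pair of pants transverse to the Seifert fibres.

The return map of these fibres is an involution of the pair of pants. It exchanges two boundary circles, rotates $\partial\Sigma$ by a half-turn, and has one fixed point $x$, whose orbit is $K_1$. On $\partial E(K^\sharp)$ the Seifert fibre has slope $2m+\ell$. So the monodromy is obtained by undoing the half-turn near $\partial\Sigma$, through angles between $\pi$ and $0$. This creates no fixed point outside $\Sigma_\partial$, and the whole map can be taken area-preserving.

At $x$ the derivative is $-1$. In $S^3\setminus K_1$ the knot $K^\sharp$ is homotopic to $m_1+2\ell_1$, so $\bG_x\cong\bG_K$.
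\end{proof}

\begin{lma}\label{recover}
The group $\pi_1(M_K)$ is non-trivial. If $(\pi_1(M_K),m_1)\cong(\pi_1(M_{K'}),m_1^{e})$ with $e=\pm1$, then $K$ is isotopic to $K'$ when $e=1$, and to its reverse when $e=-1$.
\end{lma}

\begin{proof}
Write $M_K=E(K)\cup W$, where $W$ is the filled cable space. The oriented manifold $W$, the element $m_1\in\pi_1(W)$, and the meridian and longitude $m_K,\ell_K$ on $\partial W$ are independent of $K$.

On $\partial E(K_1)$ the Seifert fibre of the cable space is $2m_1+\ell_1$, which meets the filling slope three times. So $W$ is Seifert fibred over a disc with exceptional fibres of orders $2$ and $3$; that is, $W$ is a trefoil exterior. The core $c$ of the filling is the fibre of order $3$, and $m_1=c^{\pm2}$.

Both $E(K)$ and $W$ are irreducible with incompressible boundary. So $M_K$ is Haken and its group is non-trivial. On $\partial W$ the Seifert fibre is $m_K+2\ell_K$. A Seifert piece adjacent to the boundary of a knot exterior has meridional or integral fibre slope, so the fibration of $W$ does not extend. Thus $W$ is a piece of the JSJ decomposition of $M_K$.

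The image of $m_1$ in the orbifold group $\ZZ/2*\ZZ/3$ has order three. Hence $m_1$ is not conjugate into $\pi_1(\partial W)$, and it fixes exactly one vertex of the Bass--Serre tree of the decomposition.

By Waldhausen's theorem \cite{Wa68}, the given isomorphism is induced by a homeomorphism $h:M_K\to M_{K'}$. We may assume that $h$ preserves the JSJ decompositions. By the previous paragraph $h(W)=W$, and $h_*m_1$ is conjugate to $m_1^e$ in $\pi_1(W)$. A trefoil exterior has no orientation-reversing homeomorphism, so $h$ preserves orientation.

Both $m_1$ and the Seifert fibre are non-zero in $H_1(W)\cong\ZZ$, so $h$ multiplies the fibre by $e$. It also preserves the kernel of $H_1(\partial W)\to H_1(W)$, and has determinant one on $H_1(\partial W)$. Therefore $h$ sends $(m_K,\ell_K)$ to $e(m_{K'},\ell_{K'})$. Its restriction to $E(K)$ then extends to an orientation-preserving homeomorphism of $S^3$, taking $K$ to $K'$ or to its reverse according to the sign of $e$.
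\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{cable}}

\begin{proof}[Proof of Theorem~\ref{cable}]
By \eqref{classes}, the first Chern class of $E(n)_{K^\sharp}$ is a negative multiple of the primitive class $T$. So an equivalence preserves $T$, or reverses it if the sign of one form is changed. By Theorem~\ref{formula} and Lemma~\ref{onefixed}, $\bG_K$ is the only non-trivial marked group with $\Gr(E(n)_{K^\sharp},\w;T,\bG)\ne0$. The theorem follows from Proposition~\ref{invariant}, formula \eqref{conjugate} and Lemma~\ref{recover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Kanenobu \cite{Kan86} constructed infinitely many fibred knots of genus two with the same Alexander polynomial. Choose a sequence $K^{(i)}$ of them that are distinct even up to reversal, and let $Y_i$ be the surgery on $X$ along $(K^{(i)})^\sharp$. Statement (i) follows from \eqref{classes}, \eqref{sw} and the remark on $E(1)$. For $X=E(n)$, statement (ii) follows from Theorem~\ref{cable}.

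Now let $b^+(X)>1$. Consider the primitive classes $A$ with $A\cdot A=c_1\cdot A=0$ that are proportional to the difference of two distinct basic classes of $Y_i$. There are finitely many. The class $T$ is among them, because $SW_X\ne0$ \cite{TaBook} and the Alexander polynomial in \eqref{sw} is not a monomial. Let $\mathcal G_i$ be the set of types $(G,\mu^{\pm1})$ such that $\Gr(Y_i,\w_i;A,(G,\mu))\neq0$ for one of these classes. This set is finite, and it is unchanged by equivalences and by changing the sign of the form.

The marked groups $\bG_{K^{(i)}}$ are pairwise non-isomorphic by Lemma~\ref{recover}. By Theorem~\ref{formula} and Lemma~\ref{onefixed}, $\bG_{K^{(i)}}\in\mathcal G_i$ for all but finitely many $i$. So each $Y_i$ is equivalent, up to sign, to only finitely many $Y_j$. A subsequence satisfies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{alternative}]
Take $X=E(1)$. If (ii) fails, then infinitely many $Y_i$ are diffeomorphic to one manifold $Y$. Pull their forms back to $Y$, and change signs so that the classes lie in one component of the positive cone. On a minimal manifold with $b^+=1$, inflation deforms a symplectic form to a form in any prescribed class of that component; see \cite[Theorem 2]{LL01} and its proof. So the forms can be made cohomologous. They are pairwise inequivalent by Theorem~\ref{main}.
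\end{proof}

\section{Tori of higher period and the stretch factor}\label{s:stretch}

In this section $Y=E(n)_K$. A \emph{torus of period $q$} is an embedded $J$-holomorphic torus in class $qT$. Distinct such tori are disjoint. Since $c_1$ is a negative multiple of $T$, equivalences preserve periods.

Counting tori of a large period by homology class leads to much cancellation. We will see that there is none if they are counted in the complement of the tori that come from odd-pronged singularities of the monodromy. The first task is to make such a relative count invariant.

\subsection{Counting in the complement of a link of tori}

We use the following description of generic paths.

\begin{thm}[Taubes {\cite[Section 5]{Ta96}}]\label{taubes}
Fix $P\ge1$. For generic $J$ there are finitely many tori of period at most $P$. Such a torus $C$, of period $q$, has a sign $\varepsilon(C)$ and a weight
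\[
f_C=1+\varepsilon(C)s^q+\cdots\in\ZZ[[s^q]].
\]
Along a generic path $(\w_\tau,J_\tau)$, these tori move by isotopy with constant weights modulo $s^{P+1}$, except at finitely many times. At each such time the change occurs in a small tubular neighbourhood of one torus $C_0$. Either two parallel copies of $C_0$ are born or die, or $C_0$ persists and a torus doubly covering it is born or dies. The product of the weights of the tori in the neighbourhood is unchanged modulo $s^{P+1}$.
\end{thm}

We also need a homological fact.

\begin{lma}\label{rim}
Let $\nu$ be a union of disjoint tubular neighbourhoods of tori $C_i\subset Y$.
\begin{enumerate}[label=(\roman*)]
\item The map $\bigoplus H_1(C_i)\to H_2(Y\setminus\nu)$, sending a loop to the torus of meridians over it, is injective.
\item Let $\Gamma\subset\nu$ be a union of disjoint tori, each covering some $C_i$, with every $C_i$ covered. Then $H_2(Y\setminus\nu)\to H_2(Y\setminus\Gamma)$ is injective.
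\end{enumerate}
\end{lma}

\begin{proof}
Since $H_3(Y)=0$, the Thom isomorphism gives an exact sequence
\[
0\to\bigoplus H_1(C_i)\to H_2(Y\setminus\nu)\to H_2(Y),
\]
and similarly for $\Gamma$. The induced map $\bigoplus H_1(C_i)\to H_1(\Gamma)$ is the transfer, which is injective.
\end{proof}

Fix an integer $N\ge0$, an odd prime $p>2N$ and a real number $b$. Let $J$ be generic. For a set $\Gamma$ of tori of period at most $N$, put
\[
n(\Gamma)=\sum_{A\in H_2(Y\setminus\Gamma)}\Bigl|\sum_{C\text{ of period }p,\ [C]=A}\varepsilon(C)\Bigr|.
\]
Summing over all such sets, including the empty one, define
\[
Z_{N,p,b}=\sum_{\Gamma\,:\,n(\Gamma)\ge b}\ \prod_{C\in\Gamma}(f_C-1)\ \in\ \ZZ[s]/(s^{N+1}).
\]

\begin{prp}\label{Z}
$Z_{N,p,b}$ depends only on the equivalence class of $Y$. If it is non-zero, then every generic $J$ has at least $b$ tori of period $p$.
\end{prp}

\begin{proof}
The second statement holds because $n(\Gamma)$ is at most the number of tori of period $p$. For the first, apply Theorem~\ref{taubes} with $P=p$. Consider a change in a neighbourhood $\nu_0$ of a torus $C_0$ of period $q$.

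Suppose $q>N$. The tori of period at most $N$ and their weights are unchanged. As $p$ is odd, the signed set of tori of period $p$ can change only by a parallel pair with opposite signs. So every $n(\Gamma)$ is unchanged.

Suppose $q\le N$. As $p>2N$, no torus of period $p$ lies in $\nu_0$. By Lemma~\ref{rim}, $n(\Gamma)$ depends only on the part $\Gamma'$ of $\Gamma$ outside $\nu_0$ and on whether $\Gamma$ meets $\nu_0$. The terms with $\Gamma=\Gamma'$ are unchanged. For fixed $\Gamma'$, the terms with $\Gamma\ne\Gamma'$ are either all absent or all present, and in the second case they add up to
\[
\Bigl(\prod_{C\subset\nu_0}f_C-1\Bigr)\prod_{C\in\Gamma'}(f_C-1).
\]
This is unchanged modulo $s^{N+1}$.
\end{proof}

\subsection{Periodic orbits of a pseudo-Anosov map}

Let $K$ be hyperbolic. Collapse $\partial\Sigma$ to a point $*$. The monodromy is then isotopic, relative to $*$, to a pseudo-Anosov map $\psi$ with stretch factor $\lambda>1$. We regard its periodic orbits other than $*$ as knots in $E(K)$. Such an orbit is \emph{regular} if it is not a singularity of the invariant foliations. Let $\mS$ be the set of singular orbits, other than $*$, with an odd number of prongs.

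For a finite set $\Lambda$ of orbits and a large prime $p$, put
\[
n_p(\Lambda)=\sum_{a\in H_1(E(K)\setminus\Lambda)}\Bigl|\sum_{\gamma\text{ of period }p,\ [\gamma]=a}\ind(\gamma)\Bigr|.
\]
The next lemma is a form of the sharpness criterion of Band and Boyland \cite{BB07}.

\begin{lma}\label{dynamics}
The number of orbits of period $p$ is asymptotic to $\lambda^p/p$. If $\mS\subset\Lambda$, then $n_p(\Lambda)$ equals this number. Otherwise $n_p(\Lambda)=O(\lambda_0^p)$ for some $\lambda_0<\lambda$.
\end{lma}

\begin{proof}
Let $\mathcal P$ consist of $*$, $\Lambda$ and all singular orbits, and let $M^\circ$ be the mapping torus of $\psi$ on the complement of $\mathcal P$. Let $o:H_1(M^\circ)\to\{\pm1\}$ be the orientation character of the stable line field. An orbit $\gamma$ outside $\mathcal P$ has index $-o(\gamma)$. On the meridian of an orbit in $\mathcal P\setminus\{*\}$, the value of $o$ is $-1$ exactly when the orbit is in $\mS$. So if $\mS\subset\Lambda$, then $o$ factors through $H_1(E(K)\setminus\Lambda)$, and no cancellation occurs in $n_p(\Lambda)$.

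Choose a Markov partition whose sides lie on the prongs issuing from $\mathcal P$ \cite{FLP}. Its transition matrix $A$ is primitive, with spectral radius $\lambda$. Closed paths of length $p$ in the transition graph correspond to fixed points of $\psi^p$, with a bounded number of exceptions. This gives the first statement.

The graph maps to $M^\circ$, with its edges running along flow boxes, and this map is onto on $\pi_1$. Indeed, a loop may be assumed to cross the sides of the flow boxes at generic points. Flowing forward from an unstable side, or backward from a stable side, pushes such a crossing into the interior of a rectangle.

Let $\chi$ be a unitary character of $H_1(E(K)\setminus\Lambda)$. Let $A_\chi$ be the transition matrix with its edges weighted by a unitary cocycle representing $o\chi$. Then
\[
\sum_{\gamma\text{ of period }p}\ind(\gamma)\chi(\gamma)=-\frac1p\tr A_\chi^{\,p}+O(1),
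\]
uniformly in $\chi$. Suppose $A_\chi$ has spectral radius $\lambda$. By Wielandt's equality case of the Perron--Frobenius theorem, there is a unit complex number $\zeta$ such that $o\chi$ takes the value $\zeta^l$ on every closed path of length $l$. The graph is strongly connected, so $o\chi$ factors through the fibration $H_1(M^\circ)\to\ZZ$. This is impossible if some orbit of $\mS$ is not in $\Lambda$, since $o\chi=-1$ on its meridian.

In that case, compactness of the set of characters bounds all the spectral radii by some $\lambda_1\in(1,\lambda)$. Each inner sum in $n_p(\Lambda)$ is a Fourier coefficient of the function of $\chi$ displayed above, so it is $O(\lambda_1^p)$. The number of classes that occur is polynomial in $p$, since each comes from a closed path of length $p$.
\end{proof}

\subsection{A smooth model of the monodromy}

\begin{lma}\label{model}
For each large prime $p$, the representative $\phi$ can be chosen as follows. Its orbits of period at most $p$ outside $\Sigma_\partial$ are non-degenerate, as are their iterates of period at most $p$, and they are of three kinds:
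\begin{enumerate}[label=(\alph*)]
\item the regular orbits of $\psi$ of period at most $p$, near which $\phi=\psi$;
\item orbits in thin tubes around the singular orbits other than $*$, none of period $p$;
\item orbits near the boundary, of which $O(p)$ have period $p$.
\end{enumerate}
The tubes and the neighbourhood of the boundary avoid the orbits of kind (a).
\end{lma}

\begin{proof}
Near a singular orbit or near $*$, the map $\psi$ is the composition of a finite order isometry $R$ of the flat structure with the time-one map of the $R$-invariant Hamiltonian $H=(\log\lambda)xy$. In area-preserving polar coordinates at a $k$-pronged point, $H$ is a multiple of $r^2\cos k\vartheta$.

Replace $r^2$ by a strictly increasing smooth function that is flat at $0$ and equals $r^2$ outside a small disc. The new Hamiltonian is smooth and has no closed trajectories other than the centre. In a much smaller disc, make a $C^2$-small perturbation to an $R$-invariant Morse function $H'$. Near $*$, take $H'$ to be a non-zero multiple of $r^2$. Closed trajectories of $H'$ stay in the smaller disc, where the Hessian is as small as we wish. So the non-constant ones have periods as long as we wish.

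If the discs are small enough in terms of $p$, an orbit of period at most $p$ that meets them stays in the region where this description holds. It therefore consists of critical points of $H'$. Its period divides the order of $R$. It is non-degenerate, with its iterates up to period $p$, because the Hessian is small and invertible.

Near $*$ the map is now a rotation. On a small disc, replace it by a monotone twist that is the identity near the centre, and remove a smaller open disc to recover $\Sigma$. Choose the total angle so that the result is the monodromy of $K$ relative to the boundary. This angle is bounded independently of $p$. The twist has finitely many circles of points of period at most $p$, and $O(p)$ of these have period $p$. A Morse--Bott perturbation replaces each circle by two non-degenerate orbits.
\end{proof}

\subsection{Proof of Theorem \ref{stretch}}

Let $N$ be the sum of the periods of the orbits in $\mS$. Let $p$ be a large prime, and put $b=\lambda^p/2p$. Take $\phi$ from Lemma~\ref{model} and $J_0$ from Proposition~\ref{adapted}, and let $J$ be generic and close to $J_0$.

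By Lemmas~\ref{limit} and~\ref{normal}, no $J$-holomorphic torus of period at most $p$ is close to a multiple cover of a $J_0$-curve. These tori are therefore the small deformations of the $T_\gamma$, with signs $\ind(\gamma)$, together with tori of period one near the leaves. In particular, the number of tori of period $p$ is
\begin{equation}\label{upper}
(1+o(1))\,\lambda^p/p.
\end{equation}

Only sets $\Gamma$ of total period at most $N$ contribute to $Z_{N,p,b}$. Given such a set, let $\Lambda$ be the set of orbits of $\psi$, other than $*$, near which some member of $\Gamma$ lies. The total period of $\Lambda$ is at most $N$, so $\Lambda$ ranges over a finite collection independent of $p$.

Let $\gamma$ and $\gamma'$ be regular orbits of period $p$. If they are homologous in $E(K)\setminus\Lambda$, then $T_\gamma$ and $T_{\gamma'}$ are homologous in $Y\setminus\Gamma$. If not, they differ by a non-zero combination of meridians of $\Lambda$, and the tori are not homologous in $Y\setminus\Gamma$, by Lemma~\ref{rim}. Hence
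\[
n(\Gamma)=n_p(\Lambda)+O(p).
\]
By Lemma~\ref{dynamics}, for large $p$ we have $n(\Gamma)\ge b$ exactly when $\mS\subset\Lambda$.

Because the total period is at most $N$, this happens exactly when $\Gamma$ consists of one torus near each orbit $\gamma\in\mS$, with the same period as $\gamma$. The signs of the possible choices near $\gamma$ add up to the fixed point index of the singular orbit. For $k\ge3$ prongs this index is $1$ or $1-k$. Thus
\[
Z_{N,p,b}=s^N\prod_{\gamma\in\mS}\ind(\gamma)\ne0.
\]

Now let $E(n)_{K'}$ be equivalent to $E(n)_K$, where $K'$ is hyperbolic and fibred with stretch factor $\lambda'$. By Proposition~\ref{Z}, every generic structure on $E(n)_{K'}$ has at least $\lambda^p/2p$ tori of period $p$, for all large primes $p$. Comparing with \eqref{upper} for $K'$ gives $\lambda\le\lambda'$. By symmetry $\lambda=\lambda'$.

Finally, $K$ and $K'$ have the same genus, by \eqref{classes}. A once-punctured surface of given genus has only finitely many conjugacy classes of pseudo-Anosov maps with a given stretch factor \cite[Chapter 14]{FM12}. Each determines the knot complement, and hence the knot up to mirror image and reversal \cite{GL89}. \qed

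\medskip

The proof uses only the homological linking of the tori, whereas Section~\ref{s:cables} shows that their complements contain much more information. We expect that the remaining ambiguity can be removed.

\begin{conj}
If $K$ and $K'$ are hyperbolic fibred knots and $E(n)_K$ is equivalent to $E(n)_{K'}$, then $K$ and $K'$ agree up to mirror image and reversal.
\end{conj}

\end{document}
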